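\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\Tilt}{\mathrm{Tilt}}
\newcommand{\vect}{\mathrm{vect}}
\newcommand{\triv}{\mathrm{triv}}
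\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\fm}{\mathfrak{m}}

\begin{document}

\title{Regular algebras of Hecke type and their reductions modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Artin-Schelter conjectures, in every dimension, for the
quantum symmetric algebras of Hecke symmetries in characteristic zero
whose parameter is $1$ or is not a root of unity. If such an algebra has
finite global dimension and finite Gelfand-Kirillov dimension, then the
two dimensions agree, and the algebra is a noetherian domain which is
Auslander regular and Cohen-Macaulay. It follows that every Hopf
2-cocycle twist of the coordinate ring of an affine algebraic group in
characteristic zero is noetherian. The main tool is the tower of
Frobenius twists over a finite field.
\end{abstract}

\maketitle

\section*{Introduction}

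A quantum ${\mathbb P}^{d-1}$ is the noncommutative scheme $\Proj A$
attached to an Artin-Schelter regular algebra $A$ of global dimension
$d$. To do geometry on it, one needs $A$ to be noetherian and its modules
to have a reasonable dimension theory. The definition of regularity
provides neither. So next to the classification problem stands the
following question, which goes back to \cite{ASc, ATV1, ATV2}.

\medskip

\centerline{\it Is every Artin-Schelter regular algebra a noetherian
domain with $\GKdim A=\gldim A$?}

\medskip

\noindent
The answer is conjectured to be yes. One also expects every such algebra
to be Auslander regular and Cohen-Macaulay.

In dimension three these properties follow from the classification
\cite{ATV1, ATV2, Lev}. In higher dimensions they have been checked one
family at a time. Tate and Van den Bergh treated the Sklyanin algebras
\cite{TV}. Lu, Palmieri, Wu and Zhang treated their four families of
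dimension four \cite[Theorem C]{LPWZ}, by writing one family as an Ore
extension and finding normal elements in the others. In the recent
classification of Ingalls \cite{In}, the domain property is a hypothesis,
and the noetherian property is verified by computer for the general
member of most of the families. See \cite{Ro} for a survey. These
arguments all start from explicit relations.

One of the oldest sources of regular algebras in all dimensions is the
Yang-Baxter equation. A {\it Hecke symmetry} on a finite-dimensional
vector space $V$ is a solution $R\in\End(V\otimes V)$ of the braid
equation such that $(R-q)(R+1)=0$ for a nonzero scalar $q$. Its
{\it symmetric algebra} is
\[
S(V,R)=T(V)/(\im (R-q)).
\]
The homological properties of these algebras have been studied by
Gurevich \cite{Gu}, Wambst \cite{Wa}, Hai \cite{Hai}, Davydov \cite{Da}
and Skryabin \cite{Sk}, among others. The noetherian property is known in
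special cases. For example, Gateva-Ivanova and Van den Bergh proved it
for nondegenerate involutive set-theoretic solutions \cite{GV}. But Hecke
symmetries have not been classified, and a general one comes with no
monomial basis and no evident normal element. Our main result needs none
of these.

\begin{maintheorem}
\label{thmA}
Let $k$ be a field of characteristic zero, and let $R$ be a Hecke
symmetry on $V$ whose parameter is $1$ or is not a root of unity. Suppose
that $A=S(V,R)$ has finite global dimension. Then the following are
equivalent.
\begin{enumerate}
\item[(a)] $A$ has finite Gelfand-Kirillov dimension.
\item[(b)] $A$ is noetherian.
\item[(c)] $\gldim A=\dim V$.
\item[(d)] $A$ is an Artin-Schelter regular noetherian domain, it is
Auslander regular and Cohen-Macaulay, and $\GKdim A=\gldim A$.
\end{enumerate}
\end{maintheorem}

Thus every Artin-Schelter regular algebra of this kind has all of the
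conjectured properties. Theorem \ref{thm5.3} gives a version over an
arbitrary field, which allows roots of unity of order greater than
$\dim V+1$.

The case $q=1$ has a consequence outside the graded setting. Let $G$ be
an affine algebraic group and let $J$ be a Hopf 2-cocycle on its
coordinate ring $k[G]$. Every algebra $C$ with a rational $G$-action has
a twist $C_J$. When $G$ is a torus, this is the familiar twist of a
multigraded algebra by a 2-cocycle. Gelaki proved that $k[G]_J$ is
noetherian when $G$ is connected and nilpotent, and raised the problem of
its structure for arbitrary $G$ \cite{Ge}.

\begin{maintheorem}
\label{thmB}
Let $G$ be an affine algebraic group over a field $k$ of characteristic
zero, and let $J$ be a Hopf 2-cocycle on $k[G]$. If $C$ is a finitely
generated commutative algebra with a rational $G$-action, then $C_J$ is
noetherian and $\GKdim C_J=\GKdim C$. In particular, the one-sided twist
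$k[G]_J$ and the two-sided twist $k[G]^J$, which is a cotriangular Hopf
algebra, are noetherian.
\end{maintheorem}

Both theorems are deduced from a structure theorem over finite fields.
The term {\it classical size} is explained in Definition \ref{def1.2}. It
means essentially that the exterior powers of $(V,R)$ have the usual
dimensions.

\begin{maintheorem}
\label{thmC}
Let $R$ be a Hecke symmetry of classical size, with parameter $q$, on a
$d$-dimensional space $V$ over a finite field $F$. Let
$S_0=F\langle x_1,\dots,x_d\rangle/(x_jx_i-qx_ix_j\mid i<j)$. Then there
are a nonzero finite-dimensional $F$-algebra $\bar B$ and an embedding of
graded algebras
\[
S(V,R)\longrightarrow S_0\otimes \bar B
\]
which makes $S_0\otimes\bar B$ a free left $S(V,R)$-module of finite
rank. In particular, $S(V,R)$ satisfies a polynomial identity.
\end{maintheorem}

The crucial step is a counting argument. The symmetry $R$ defines a
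tensor functor on the polynomial representations of quantum $GL_d$. In
characteristic $p$ the natural representation has infinitely many
Frobenius twists, all of dimension $d$. Each commutes with $V$ through a
matrix of size $d^2$. Over a finite field, two of these matrices must
coincide. The ``ratio'' of the two Frobenius twists is then central. It
plays the role of the Lang map, and it forces finiteness over the center.

Several of the ingredients are borrowed. Reduction to finite fields was
used to prove noetherianity in \cite{ATV1}. The use of Steinberg modules
in Section \ref{sect2} is the method of \cite{BEO, Co}. The algebra of
Section \ref{sect3} is a bi-Galois object in the sense of
\cite{Ul, Sch}. The properties of regular PI algebras are due to Stafford
and Zhang \cite{StaZ}. To our knowledge, Theorem \ref{thm4.1} and its
consequences are new. We do not settle the conjectures for all regular
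algebras: the method needs a Hecke symmetry, and a regular algebra need
not have one.

The paper is arranged as follows. Section \ref{sect1} contains the
definitions, and shows that regularity implies classical size. In Section
\ref{sect2} we attach a tensor functor to a Hecke symmetry over a finite
field. In Section \ref{sect3} we use it to construct an algebra $B$ which
compares $S(V,R)$ with $S_0$. In Section \ref{sect4} we show that $B$ is
finite over its center, and we prove Theorem \ref{thmC}. Section
\ref{sect5} lifts the conclusions to arbitrary fields. Theorems
\ref{thmA} and \ref{thmB} are proved in Section \ref{sect6}, where we
also obtain some regular algebras that are not Koszul.

\section{Regular algebras and Hecke symmetries}
\label{sect1}

In this section we fix terminology, and we translate the hypotheses of
Theorem \ref{thmA} into a condition that survives reduction modulo $p$.

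A connected graded algebra $A$ over a field $k$ is {\it Artin-Schelter
regular} (or {\it AS regular}) if
\begin{enumerate}
\item[(AS1)] its global dimension $d$ is finite,
\item[(AS2)] $\Ext^i_A(k,A)$ is zero for $i\neq d$ and one-dimensional
for $i=d$, and
\item[(AS3)] its Gelfand-Kirillov dimension is finite.
\end{enumerate}
Noetherian always means left and right noetherian. The {\it grade} $j(M)$
of a module $M$ is the least $i$ with $\Ext^i_A(M,A)\neq0$. A noetherian
algebra of finite global dimension is {\it Auslander regular} if
$j(N)\geq i$ for every submodule $N$ of $\Ext^i_A(M,A)$, for all $i$ and
all finitely generated left or right modules $M$. It is
{\it Cohen-Macaulay} if $j(M)+\GKdim M=\GKdim A$ for all such $M\neq0$.
For a connected graded algebra it is enough to check these two conditions
on graded modules \cite{Ek, Lev}. The Hilbert series of a graded space
$M$ is written $H_M(t)$.

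\begin{theorem}
\label{thm1.1}
\cite{StaZ}
A noetherian connected graded PI algebra of finite global dimension is a
domain, and it is Auslander regular and Cohen-Macaulay.
\end{theorem}

Let $V$ be a vector space of dimension $d$. For $R\in\End(V\otimes V)$,
let $R_j$ denote $R$ acting on the factors $j$ and $j+1$ of
$V^{\otimes n}$. Then $R$ is a Hecke symmetry with parameter
$q\in k^\times$ if
\[
R_1R_2R_1=R_2R_1R_2\qquad\text{and}\qquad (R-q)(R+1)=0.
\]
We make no further nondegeneracy assumption. The $R_j$ define an action
on $V^{\otimes n}$ of the Hecke algebra ${\mathcal H}_n$ of the symmetric
group ${\mathfrak S}_n$, whose standard basis we denote by $\{T_w\}$. Put
\[
\Lambda^0=k,\qquad \Lambda^1=V,\qquad
\Lambda^i=\bigcap_{j=1}^{i-1}\im(R_j-q)\subset V^{\otimes i}\quad(i\geq2).
\]
Write $[n]=1+q+\dots+q^{n-1}$ and $[n]!=[1][2]\cdots[n]$. The
antisymmetrizer is
\[
a_i=\sum_{w\in{\mathfrak S}_i}(-q)^{-\mathrm{length}(w)}\,T_w .
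\]
If $[i]!\neq0$, then $e_i=q^{i(i-1)/2}a_i/[i]!$ is an idempotent, and its
image on $V^{\otimes i}$ is $\Lambda^i$.

The {\it Koszul complex} of $A=S(V,R)$ is
\[
\cdots\to A\otimes\Lambda^i\to\cdots\to A\otimes\Lambda^2\to
A\otimes V\to A\to k\to0 .
\]
Its differential uses the inclusion
$\Lambda^i\subset V\otimes\Lambda^{i-1}$ and multiplies the first factor
into $A$. The algebra is {\it Koszul} if this complex is exact.

\begin{definition}
\label{def1.2}
A Hecke symmetry on a space of dimension $d$ has {\it classical size} if
$[d+1]!\neq0$ and $\dim\Lambda^i=\binom{d}{i}$ for $0\leq i\leq d+1$.
\end{definition}

Let $R^{\mathrm{op}}$ be the conjugate of $R$ by the flip of
$V\otimes V$. It is a Hecke symmetry, it has classical size if $R$ does,
and $S(V,R^{\mathrm{op}})=S(V,R)^{\mathrm{op}}$. This lets us pass
between left and right.

\begin{lemma}
\label{lem1.3}
Let $k$, $R$ and $A$ be as in Theorem \ref{thmA}. Then conditions
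\textup{(a)} and \textup{(c)} of that theorem are each equivalent to $R$
having classical size.
\end{lemma}

\begin{proof}
Our assumptions on $k$ and $q$ give $[n]\neq0$ for all $n\geq 1$. In this
case $A$ is Koszul \cite{Gu, Wa}. So $h(t)=\sum_i(\dim\Lambda^i)t^i$ is a
polynomial of degree $r=\gldim A$, and $H_A(t)=1/h(-t)$. By a theorem of
Hai \cite{Hai} and Davydov \cite{Da}, all roots of $h$ are real and
negative. Write
\[
h(t)=\prod_{j=1}^r(1+\alpha_jt),\qquad \alpha_j>0 .
\]
Then $\sum\alpha_j=d$ and $\prod\alpha_j=\dim\Lambda^r\geq1$.

If $\GKdim A<\infty$, then $\alpha_j\leq1$ for all $j$, and so all
$\alpha_j=1$. If $r=d$, then all $\alpha_j=1$ by the inequality of
arithmetic and geometric means. In both cases $h(t)=(1+t)^d$. Conversely,
classical size gives $h(t)=(1+t)^d$, and this implies (a) and (c).
\end{proof}

\begin{remark}
\label{rem1.4}
Finite global dimension alone is not enough in Theorem \ref{thmA}.
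Gurevich constructed Hecke symmetries with $\gldim A=2$ and $\dim V\geq3$
\cite{Gu}. Their symmetric algebras have exponential growth.
\end{remark}

\section{The tensor functor of a Hecke symmetry}
\label{sect2}

In this section and the next two, $F$ is a finite field of characteristic
$p$, and $q\in F^\times$ has multiplicative order $\ell\geq1$. We recall
some facts about quantum $GL_d$. We then show that a Hecke symmetry of
classical size defines an exact tensor functor on its polynomial
representations.

\subsection{Quantum $GL_d$}

Let $V_0$ have basis $x_1,\dots,x_d$. The standard Hecke symmetry on
$V_0$ is
\[
R_0(x_i\otimes x_j)=
\begin{cases}
x_j\otimes x_i & \text{if } i<j,\\
q\,x_i\otimes x_i & \text{if } i=j,\\
q\,x_j\otimes x_i+(q-1)\,x_i\otimes x_j & \text{if } i>j.
\end{cases}
\]
Its symmetric algebra is the skew polynomial ring $S_0$ of Theorem
\ref{thmC}. This ring is Koszul, and it is finite over the central
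polynomial ring $F[x_1^\ell,\dots,x_d^\ell]$. Write $\Lambda_0^i$ for the
exterior powers of $(V_0,R_0)$.

Let $O=\bigoplus_{n\geq0}O_n$ be the universal bialgebra with generators
$c_{ij}$ of degree one such that $x_j\mapsto\sum_ix_i\otimes c_{ij}$ is a
coaction and $R_0$ is a comodule map. Up to indexing conventions, this is
the quantum matrix bialgebra of Dipper and Donkin \cite{DD}. Let $\Pol$
be the monoidal category of finite-dimensional right $O$-comodules. It is
the direct sum of the categories of $O_n$-comodules, that is, of the
module categories of the $q$-Schur algebras.

We use the following known facts. When $q=1$ they are facts about the
algebraic group $GL_d$, for which see also \cite{Ja}.

\begin{enumerate}
\item[(Q1)] $O$ is a domain, and the ordered monomials in the $c_{ij}$
form a basis. The quantum determinant $\delta\in O_d$ is group-like,
$\delta O_n=O_n\delta$ for all $n$, and $O[\delta^{-1}]$ is a
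coquasitriangular Hopf algebra \cite{DD, Do2}.

\item[(Q2)] Let $N=\ell p^r$ with $r\geq0$. Then the elements $c_{ij}^N$
are central in $O$, and $\Delta(c_{ij}^N)=\sum_hc_{ih}^N\otimes c_{hj}^N$
\cite{DD}, \cite[Chapter 3]{Do2}.

\item[(Q3)] The map from ${\mathcal H}_n$ to the algebra of comodule
endomorphisms of $V_0^{\otimes n}$ is surjective \cite{DPS}. Its kernel
is zero if $n\leq d$, and is the ideal generated by $a_{d+1}$ if $n>d$
\cite{Ha}.

\item[(Q4)] The $q$-Schur algebras are quasi-hereditary. A comodule is
{\it tilting} if it has both a good filtration and a Weyl filtration. The
tilting comodules form a subcategory $\Tilt\subset\Pol$ closed under
tensor products and direct summands. Its indecomposable objects
$T(\lambda)$ are indexed by the partitions with at most $d$ parts. If
$\lambda'$ is the transpose of $\lambda$, then
$\Lambda_0^{\lambda'_1}\otimes\Lambda_0^{\lambda'_2}\otimes\cdots$ is the
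direct sum of $T(\lambda)$ and some $T(\mu)$ with $\mu<\lambda$
\cite[Chapter 3]{Do2}. The natural functor $K^b(\Tilt)\to D^b(\Pol)$ is
an equivalence \cite{Ri, Hap}.

\item[(Q5)] For induction from the Borel subgroup of quantum $GL_d$, the
tensor identity and Kempf's vanishing theorem hold \cite{Do1}. If
$N=\ell p^r$ and $\mu=(N-1)(d-1,\dots,1,0)$, then the induced module
$\nabla(\mu)$, the {\it Steinberg module}, is simple and tilting
\cite[Chapter 3]{Do2}.
\end{enumerate}

\begin{lemma}
\label{lem2.1}
For every $X\in\Pol$ there is a nonzero $T\in\Tilt$ with
$X\otimes T\in\Tilt$.
\end{lemma}

\begin{proof}
Let $T=\nabla(\mu)$ be as in (Q5). Take $N$ so large that $\mu+\lambda$
is dominant for every weight $\lambda$ of $X$ and of its dual $X^*$. Over
the Borel subgroup, the tensor product of $X$ with the character $\mu$
has a filtration whose factors are the characters $\mu+\lambda$. By the
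tensor identity and Kempf's theorem, $X\otimes T$ has a filtration whose
factors are the $\nabla(\mu+\lambda)$. This is a good filtration.

The module $T^*$ is the tensor product of $T$ with a power of the
determinant, and tensor products commute up to isomorphism by (Q1). So
the same argument shows that $(X\otimes T)^*\cong X^*\otimes T^*$ has a
good filtration. Hence $X\otimes T$ also has a Weyl filtration.
\end{proof}

\subsection{The functor}

Let $\vect$ be the category of finite-dimensional $F$-vector spaces. All
monoidal functors are strong monoidal and linear.

\begin{proposition}
\label{prop2.2}
Let $R$ be a Hecke symmetry of classical size with parameter $q$ on a
$d$-dimensional $F$-space $V$. There is an exact monoidal functor
$\Phi:\Pol\to\vect$ such that $\Phi(V_0)=V$, $\Phi(R_0)=R$, and
$\dim\Phi(X)=\dim X$ for all $X$.
\end{proposition}

\begin{proof}
Since $\Lambda^{d+1}=0$, the element $a_{d+1}$ acts as zero on
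$V^{\otimes(d+1)}$. By (Q3), the action of ${\mathcal H}_n$ on
$V^{\otimes n}$ therefore factors through the comodule endomorphisms of
$V_0^{\otimes n}$. There are no nonzero maps between different tensor
powers of $V_0$. So $V_0^{\otimes n}\mapsto V^{\otimes n}$ is a monoidal
functor, and it extends to direct sums and direct summands. For $i\leq d$
the comodule $\Lambda_0^i$ is the summand of $V_0^{\otimes i}$ cut out by
$e_i$. By (Q4) we have obtained a monoidal functor
\[
\Phi:\Tilt\to\vect,\qquad\text{with}\quad\Phi(\Lambda_0^i)=\Lambda^i .
\]
It preserves the dimension of each $\Lambda_0^i$, because $R$ has
classical size. Hence it preserves the dimensions of their tensor
products. By (Q4) and induction on $\lambda$, it preserves the dimension
of every $T(\lambda)$.

Apply $\Phi$ termwise to complexes, and use the monoidal equivalence
$K^b(\Tilt)\simeq D^b(\Pol)$. This gives a triangulated monoidal functor
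\[
\tilde\Phi:D^b(\Pol)\to D^b(\vect).
\]
Let $X\in\Pol$ and choose $T$ as in Lemma \ref{lem2.1}. Then
$\tilde\Phi(X)\otimes\Phi(T)\cong\Phi(X\otimes T)$ has cohomology only in
degree zero. Since $\Phi(T)\neq0$, the same is true of $\tilde\Phi(X)$.
Therefore $X\mapsto H^0\tilde\Phi(X)$ is an exact monoidal functor on
$\Pol$ extending $\Phi$. It preserves dimensions, as one sees by taking
the Euler characteristic of a complex of tilting comodules that
represents $X$.
\end{proof}

We apply $\Phi$ to graded comodules with finite-dimensional components
one degree at a time. It sends comodule algebras to algebras.

\begin{corollary}
\label{cor2.3}
With $R$ and $\Phi$ as above, $\Phi(S_0)=S(V,R)$. This algebra is Koszul,
has global dimension $d$, and has Hilbert series $(1-t)^{-d}$.
\end{corollary}

\begin{proof}
The degree $n$ part of $S_0$ is the quotient of $V_0^{\otimes n}$ by the
images of the maps $(R_0)_j-q$. Since $\Phi$ is exact and monoidal,
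$\Phi(S_0)=S(V,R)$. The Koszul complex of $S_0$ is an exact complex of
comodules, and $\Phi$ takes it to the Koszul complex of $S(V,R)$.
\end{proof}

\section{The comparison algebra}
\label{sect3}

Let $\Phi:\Pol\to\vect$ be an exact monoidal functor that preserves
dimensions. In this section we construct an algebra $B$ over which $\Phi$
becomes isomorphic to the forgetful functor. Only polynomial comodules
are available to us, so we give the construction in full.

The bialgebra $O$ is a right comodule algebra over itself. Hence
\[
B^+=\bigoplus_{n\geq0}\Phi(O_n)
\]
is a connected graded algebra. If $X\subset O_m$ and $Y\subset O_n$ are
subcomodules, then $XY$ is the image of $X\otimes Y$ under
multiplication. Exactness of $\Phi$ gives
\[
\Phi(XY)=\Phi(X)\Phi(Y)\quad\text{in } B^+ .
\]
Let $\bar\delta$ be a basis of the one-dimensional space
$\Phi(F\delta)\subset B^+_d$.

\begin{lemma}
\label{lem3.1}
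The algebra $B^+$ is generated by $B^+_1$. The element $\bar\delta$ is a
non-zero-divisor, and $\bar\delta B^+_n=B^+_n\bar\delta$ for all $n$.
Some positive power of $\bar\delta$ is central.
\end{lemma}

\begin{proof}
We have $O_n=O_1^n$ and $\delta O_n=O_n\delta$. The multiplication maps
$F\delta\otimes O_n\to O_{n+d}$ and $O_n\otimes F\delta\to O_{n+d}$ are
injective. Applying $\Phi$ gives the first two assertions. Conjugation by
$\bar\delta$ is then a graded automorphism of $B^+$. It has finite order,
because it is determined by its action on the finite set $B^+_1$.
\end{proof}

We define $B=B^+[\bar\delta^{-1}]$. This algebra contains $B^+$, so it is
nonzero.

For $X\in\Pol$, let $X^{\triv}$ be the same vector space with the trivial
coaction. The coaction $X\to X^{\triv}\otimes O$ is a map of comodules.
Applying $\Phi$ to it gives a linear map
\[
u_X:\Phi(X)\to X\otimes B^+ .
\]
After a choice of bases in $\Phi(X)$ and $X$, we regard $u_X$ as a square
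matrix with entries in $B^+$. Let $C(X)\subset O$ be the span of the
matrix coefficients of $X$.

\begin{lemma}
\label{lem3.2}
\mbox{}
\begin{enumerate}
\item[(a)] $u_X$ is natural in $X$.
\item[(b)] If $u_X(\xi)=\sum x\otimes b$ and
$u_Y(\eta)=\sum x'\otimes b'$, then
$u_{X\otimes Y}(\xi\otimes\eta)=\sum x\otimes x'\otimes bb'$.
\item[(c)] The entries of $u_X$ span $\Phi(C(X))$.
\item[(d)] The matrix $u_X$ is invertible over $B$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) are obtained by applying $\Phi$ to the corresponding
identities for the coactions. The components of the coaction with respect
to a basis of $X$ are comodule maps $X\to O$ whose images span $C(X)$.
Applying $\Phi$ gives (c).

For (d), write the coaction as $x\mapsto\sum x_{(0)}\otimes x_{(1)}$, and
consider
\[
\gamma:X\otimes O\to X^{\triv}\otimes O,\qquad
x\otimes f\mapsto\sum x_{(0)}\otimes x_{(1)}f .
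\]
This is a map of comodules. Over the Hopf algebra $O[\delta^{-1}]$, with
antipode $s$, the same formula defines a bijection. Its inverse is
$x\otimes f\mapsto\sum x_{(0)}\otimes s(x_{(1)})f$. Choose $m$ with
$s(C(X))\delta^m\subset O$. Then $\gamma$ is injective, and its image
contains $X^{\triv}\otimes\delta^mO$.

The map $\Phi(\gamma):\Phi(X)\otimes B^+\to X\otimes B^+$ is the map of
free right $B^+$-modules with matrix $u_X$. By exactness it is injective,
and its image contains
$X\otimes\bar\delta^mB^+=X\otimes B^+\bar\delta^m$. So it becomes
bijective when $\bar\delta$ is inverted.
\end{proof}

\begin{proposition}
\label{prop3.3}
Let $A=\Phi(S_0)$, and let $\bar B$ be a nonzero factor algebra of $B$.
The maps $u_X$ define an injective algebra homomorphism
$u:A\to S_0\otimes\bar B$. As a left $A$-module, $S_0\otimes\bar B$ is
isomorphic to $A\otimes\bar B$.
\end{proposition}

\begin{proof}
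The multiplication of $S_0$ is a comodule map. So $u$ is a homomorphism
by Lemma \ref{lem3.2}(a,b). An invertible matrix over $B$ stays
invertible over $\bar B$. By Lemma \ref{lem3.2}(d), the map
\[
A\otimes\bar B\to S_0\otimes\bar B,\qquad a\otimes b\mapsto u(a)(1\otimes b),
\]
is therefore bijective in each degree. It is left $A$-linear. Taking
$b=1$ shows that $u$ is injective.
\end{proof}

\section{Frobenius twists}
\label{sect4}

We keep the notation of Section \ref{sect3}. The following theorem is the
heart of the paper.

\begin{theorem}
\label{thm4.1}
The algebra $B$ is a finitely generated module over a finitely generated
central subalgebra. In particular, $B$ has a nonzero finite-dimensional
factor algebra.
\end{theorem}

\begin{proof}
For $r\geq0$ put $N_r=\ell p^r$. By (Q2), the matrix $(c_{ij}^{N_r})$
defines a $d$-dimensional comodule $U_r$, the $r$th Frobenius twist. Its
coefficient space $C_r=C(U_r)\subset O_{N_r}$ is central in $O$. Put
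$V=\Phi(V_0)$. Both $V$ and $\Phi(U_r)$ have dimension $d$. Fix bases of
these spaces, and let
\[
z=u_{V_0},\qquad y^{(r)}=u_{U_r}.
\]
These are invertible $d\times d$ matrices over $B$. The entries of $z$
span $B^+_1$, and those of $y^{(r)}$ span $\Phi(C_r)$.

For $w\in M_d(B)$, let $w_1$ and $w_2$ be its two copies in the algebra
$M_d(F)\otimes M_d(F)\otimes B$. Thus $w_1w'_2$ has entries
$w_{ai}w'_{bj}$, and $w'_2w_1$ has entries $w'_{bj}w_{ai}$.

\medskip

{\it Step 1: commutation relations.} Since $C_r$ is central, the flip
$\sigma_r:U_r\otimes V_0\to V_0\otimes U_r$ is an isomorphism of
comodules. Compose $\Phi(\sigma_r):\Phi(U_r)\otimes V\to V\otimes\Phi(U_r)$
with the flip of vector spaces. The result is an automorphism of
$\Phi(U_r)\otimes V$, whose matrix we call $\rho_r\in GL_{d^2}(F)$. By
Lemma \ref{lem3.2}(a),
\[
(\sigma_r\otimes1)\circ u_{U_r\otimes V_0}=u_{V_0\otimes U_r}\circ\Phi(\sigma_r).
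\]
By Lemma \ref{lem3.2}(b), this says that
\begin{equation}
\label{E4.1.1}
y^{(r)}_1\,z_2=z_2\,y^{(r)}_1\,\rho_r .
\end{equation}

\medskip

{\it Step 2: central elements.} The group $GL_{d^2}(F)$ is finite, so
there are $r<r'$ with $\rho_r=\rho_{r'}$. Call this matrix $\rho$, and
put
\[
y=y^{(r)},\qquad y'=y^{(r')},\qquad g=y'y^{-1}\in M_d(B).
\]
Using \eqref{E4.1.1} first for $r$ and then for $r'$, we get
\[
g_1z_2\,y_1\rho=g_1y_1z_2=y'_1z_2=z_2y'_1\rho=z_2g_1\,y_1\rho .
\]
Since $y_1\rho$ is invertible, $g_1z_2=z_2g_1$. In other words, every
entry of $g$ commutes with every entry of $z$. By Lemma \ref{lem3.1}, the
entries of $g$ commute with $B^+$, and so they are central in $B$.

Let $Z$ be the subalgebra generated by the entries of $g$ and by
$\bar\delta^{\pm m}$, where $\bar\delta^m$ is central and $m>0$. It is a
finitely generated central subalgebra. The equation $y'=gy$ gives
\begin{equation}
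\label{E4.1.2}
\Phi(C_{r'})\subset Z\,\Phi(C_r).
\end{equation}

\medskip

{\it Step 3: finiteness.} Write $N=N_r$ and $N'=N_{r'}$, and let
$n>d^2N'$. In an ordered monomial of degree $n$ in the $d^2$ generators
$c_{ij}$, some exponent is at least $N'$. By (Q1) and (Q2) it follows
that $O_n=C_{r'}O_{n-N'}$. Applying $\Phi$ and then \eqref{E4.1.2}, we
find
\[
B^+_n=\Phi(C_{r'})B^+_{n-N'}\subset Z\,\Phi(C_r)B^+_{n-N'}
\subset Z\,B^+_{n-(N'-N)} .
\]
Since $N'>N$, induction on $n$ shows that $B^+\subset ZW$, where $W$ is
the finite-dimensional space $\bigoplus_{n\leq d^2N'}B^+_n$. As
$\bar\delta^{-m}\in Z$, we conclude that $B=ZW$.

Finally, let ${\mathfrak n}$ be a maximal ideal of $Z$. The $Z$-module
$B$ is finitely generated and faithful, so $B/{\mathfrak n}B\neq0$ by
Nakayama's lemma. This factor algebra is finite-dimensional, because
$Z/{\mathfrak n}$ is a finite field.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
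Let $\Phi$ be the functor of Proposition \ref{prop2.2}, and let $\bar B$
be a nonzero finite-dimensional factor algebra of $B$. We place $\bar B$
in degree zero. Corollary \ref{cor2.3} and Proposition \ref{prop3.3} give
the embedding and the freeness. The algebra $S_0\otimes\bar B$ is finite
over its center, so its subalgebras are PI.
\end{proof}

\begin{corollary}
\label{cor4.2}
Let $R$ be a Hecke symmetry of classical size over $F$, and let $\kappa$
be any field containing $F$. Then $S(V,R)\otimes\kappa$ is a noetherian
domain, and it is Auslander regular and Cohen-Macaulay.
\end{corollary}

\begin{proof}
Put $A=S(V,R)\otimes\kappa$ and $E=S_0\otimes\bar B\otimes\kappa$. The
algebra $E$ is finite over a central polynomial ring, so it is noetherian
and PI. By Theorem \ref{thmC}, it contains $A$ and is a nonzero free left
$A$-module. Hence $I\mapsto IE$ sends strictly ascending chains of right
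ideals of $A$ to strictly ascending chains of right ideals of $E$. So $A$
is right noetherian. The same argument for $R^{\mathrm{op}}$ shows that
$A$ is left noetherian. By Corollary \ref{cor2.3}, $A$ has finite global
dimension. Now apply Theorem \ref{thm1.1}.
\end{proof}

\section{Lifting to an arbitrary field}
\label{sect5}

In this section we remove the assumption that $R$ is defined over a
finite field. Let $\cO$ be a valuation ring with fraction field $k$ and
residue field $\kappa$. We do not assume that $\cO$ is discrete. We use
two standard facts: a finitely generated torsion-free $\cO$-module is
free, and the rank of a matrix over $\cO$ is at least the rank of its
reduction. A bar denotes reduction to $\kappa$.

\begin{lemma}
\label{lem5.1}
Let $R$ be a Hecke symmetry on $\cO^d$ such that $q$ and $[d+1]!$ are
units of $\cO$. Suppose that $\bar R$ has classical size and that its
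symmetric algebra is Koszul. Put $\cA=T(\cO^d)/(\im(R-q))$. Then every
$\cA_n$ is a free $\cO$-module, and $\cA\otimes k$ is Koszul.
\end{lemma}

\begin{proof}
For $i\leq d+1$, let $\Lambda^i$ be the image of the idempotent $e_i$ on
$(\cO^d)^{\otimes i}$. It is a direct summand, free of rank
$\binom{d}{i}$, and its formation commutes with base change. Thus the
Koszul complex is defined over $\cO$.

Let $n\geq1$, and suppose that $\cA_m$ is free for all $m<n$. Then
\[
0\to\cA_{n-d}\otimes\Lambda^d\to\cdots\to\cA_{n-2}\otimes\Lambda^2
\to\cA_{n-1}\otimes\Lambda^1
\]
is a complex of free modules of finite rank, and the cokernel of its last
map is $\cA_n$. Its reduction has homology only in the last position.
Since $\cO$ is local, the complex is a resolution of $\cA_n$, and $\cA_n$
is free. Both assertions follow by induction on $n$.
\end{proof}

\begin{proposition}
\label{prop5.2}
Let $\cA$ be an ${\mathbb N}$-graded $\cO$-algebra such that $\cA_0=\cO$
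and every $\cA_n$ is free of finite rank. Suppose that $\bar\cA$ is a
noetherian domain with Hilbert series $(1-t)^{-d}$, and that it is
Auslander regular and Cohen-Macaulay. Then $A=\cA\otimes k$ has the same
properties.
\end{proposition}

\begin{proof}
The hypotheses are left-right symmetric, so we consider right modules
only. Clearly $H_A(t)=(1-t)^{-d}$.

Every nonzero homogeneous element of $A$ has a scalar multiple that lies
in $\cA$ and has nonzero reduction. Since $\bar\cA$ is a domain, so is
$A$.

Let $I$ be a graded right ideal of $A$. The components of
$\cA/(I\cap\cA)$ are finitely generated and torsion-free, hence free. So
the image of $I\cap\cA$ in $\bar\cA$ is a right ideal with the same
Hilbert series as $I$. It follows that a strictly ascending chain of
graded right ideals of $A$ gives one in $\bar\cA$. Therefore $A$ is
noetherian.

Let $M$ be a nonzero finitely generated graded $A$-module, and put
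$c=d-\GKdim M$. Let ${\mathcal M}$ be the $\cA$-submodule spanned by a
finite set of homogeneous generators of $M$. Its components are free over
$\cO$, so $\bar{\mathcal M}$ has the same Hilbert series as $M$. Lift
minimal generators of $\bar{\mathcal M}$ to ${\mathcal M}$. By Nakayama's
lemma in each degree, we get a surjection from a free $\cA$-module onto
${\mathcal M}$. Its kernel has free components, and reduces to the first
syzygy of $\bar{\mathcal M}$. Repeating this step, we lift the minimal
free resolution of $\bar{\mathcal M}$ to a finite free resolution $P$ of
${\mathcal M}$. In particular, $A$ has finite global dimension.

In each degree, the $\cA$-dual of $P$ is a complex of free $\cO$-modules
of finite rank. Comparing the ranks of its maps over $k$ and over
$\kappa$ gives
\[
\dim_k\Ext^i_A(M,A)_n\leq\dim_\kappa\Ext^i_{\bar\cA}(\bar{\mathcal M},\bar\cA)_n
\]
for all $i$ and $n$. Since $\bar\cA$ is Auslander regular and
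Cohen-Macaulay, we obtain
\begin{equation}
\label{E5.2.1}
\Ext^i_A(M,A)=0\ \text{ for } i<c,\qquad
\GKdim\Ext^i_A(M,A)\leq d-i\ \text{ for all } i .
\end{equation}

Write $H_M(t)=f(t)/(1-t)^d$, where the Laurent polynomial $f$ is read off
from $P$. Dualizing $P$ gives
\begin{equation}
\label{E5.2.2}
\sum_i(-1)^iH_{\Ext^i_A(M,A)}(t)=\frac{f(t^{-1})}{(1-t)^d}.
\end{equation}
The right side has order exactly $c-d$ at $t=1$. By \eqref{E5.2.1}, every
term on the left with $i\neq c$ has larger order there. Hence
$\Ext^c_A(M,A)\neq0$, and $j(M)=c$. This is the Cohen-Macaulay property.

Finally, if $N$ is a nonzero graded submodule of $\Ext^i_A(M,A)$, then
$j(N)=d-\GKdim N\geq i$ by \eqref{E5.2.1}. So $A$ is Auslander regular.
\end{proof}

\begin{theorem}
\label{thm5.3}
Let $k$ be any field, and let $R$ be a Hecke symmetry of classical size
on a $d$-dimensional $k$-space $V$. Then $A=S(V,R)$ is a Koszul, AS
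regular, noetherian domain with Hilbert series $(1-t)^{-d}$. It is
Auslander regular and Cohen-Macaulay, and $\GKdim A=\gldim A=d$.
\end{theorem}

\begin{proof}
Choose a basis of $V$. Let ${\mathfrak o}$ be the subring of $k$
generated by $q^{\pm1}$, the inverse of $[d+1]!$, and the matrix entries
of $R$. Let $\fm$ be a maximal ideal of ${\mathfrak o}$. Since
${\mathfrak o}$ is a finitely generated ring, the field
$F={\mathfrak o}/\fm$ is finite. For $i\leq d+1$, the image of $e_i$ over
the domain ${\mathfrak o}$ is projective of constant rank $\binom{d}{i}$.
So the reduction of $R$ modulo $\fm$ has classical size.

By Chevalley's extension theorem, there is a valuation ring $\cO$ of $k$
that contains ${\mathfrak o}$ and whose maximal ideal lies over $\fm$.
Its residue field $\kappa$ contains $F$. Let
$\cA=T(\cO^d)/(\im(R-q))$, so that $A=\cA\otimes k$. By Corollaries
\ref{cor2.3} and \ref{cor4.2}, $\bar\cA$ is a Koszul noetherian domain
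with Hilbert series $(1-t)^{-d}$, and it is Auslander regular and
Cohen-Macaulay. By Lemma \ref{lem5.1} and Proposition \ref{prop5.2}, the
same is true of $A$.

The Koszul complex shows that $\gldim A=d$, and the Hilbert series shows
that $\GKdim A=d$. The Cohen-Macaulay property gives $\Ext^i_A(k,A)=0$
for $i\neq d$. Now apply \eqref{E5.2.2} with $M=k$ and $f(t)=(1-t)^d$. It
shows that $\Ext^d_A(k,A)$ has Hilbert series $t^{-d}$. So $A$ is AS
regular.
\end{proof}

\section{Regular algebras and cocycle twists}
\label{sect6}

In this section we prove the remaining main theorems and give an
application.

\begin{proof}[Proof of Theorem \ref{thmA}]
By Lemma \ref{lem1.3}, (a) and (c) are both equivalent to $R$ having
classical size. By Theorem \ref{thm5.3}, this implies (d). Clearly (d)
implies (b). Finally, a noetherian connected graded algebra of finite
global dimension has finite GK-dimension \cite{SteZ}, so (b) implies (a).
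\end{proof}

In particular, a noetherian algebra $S(V,R)$ as in Theorem \ref{thmA} has
exactly $\gldim A$ minimal generators. So \cite[Question 1.6]{LPWZ} has a
positive answer for these algebras.

Now let $G$ be an affine algebraic group over a field $k$ of
characteristic zero. A {\it Hopf 2-cocycle} is a normalized,
convolution-invertible form $J:k[G]\otimes k[G]\to k$ such that the maps
\[
X\otimes Y\to X\otimes Y,\qquad
x\otimes y\mapsto\sum x_{(0)}\otimes y_{(0)}\,J(x_{(1)},y_{(1)}),
\]
define a monoidal structure on the forgetful functor from rational
$G$-modules to vector spaces; see \cite{EG, Ge}. We denote the resulting
monoidal functor by $\Phi_J$. For an algebra $C$ with a rational
$G$-action, the twist is $C_J=\Phi_J(C)$. It is the vector space $C$ with
the product
\[
a*b=\sum a_{(0)}b_{(0)}\,J(a_{(1)},b_{(1)}).
\]

\begin{lemma}
\label{lem6.1}
Let $W$ be a finite-dimensional rational $G$-module. Then $\Sym(W)_J$ is
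the symmetric algebra of a Hecke symmetry of classical size with $q=1$.
\end{lemma}

\begin{proof}
Let $R$ be the image under $\Phi_J$ of the flip of $W\otimes W$. It
satisfies the braid equation and $R^2=1$. The functor $\Phi_J$ is exact
and monoidal, and it preserves dimensions. So it takes $\Sym(W)$ to
$S(W,R)$, and it takes the exterior powers of $W$ to the spaces
$\Lambda^i$ of $R$. The latter therefore have the usual dimensions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Choose a finite-dimensional $G$-submodule $W\subset C$ that contains $1$
and generates $C$. The surjection $\Sym(W)\to C$ is a map of
$G$-algebras, so it gives a surjection $\Sym(W)_J\to C_J$. The first
algebra is noetherian by Lemma \ref{lem6.1} and Theorem \ref{thm5.3}.
Hence so is $C_J$.

The product of two $G$-submodules of $C$ is the same subspace for the old
and the new multiplication. So the powers of $W$ agree in $C$ and in
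$C_J$, and $\GKdim C_J=\GKdim C$.

For $k[G]_J$, let $G$ act on $k[G]$ by right translation. The Hopf
algebra $k[G]^J$ is obtained by twisting on the right by $J$ and on the
left by $J^{-1}$. It is thus the twist of $k[G]$ by a Hopf 2-cocycle for
$G\times G$, acting by left and right translation.
\end{proof}

Theorem \ref{thm5.3} also produces regular algebras that are not Koszul.

\begin{corollary}
\label{cor6.2}
Let ${\mathfrak g}$ be a finite-dimensional positively graded Lie algebra
over a field of characteristic zero. Let $G$ act rationally on
${\mathfrak g}$ by graded automorphisms, and let $J$ be a Hopf 2-cocycle
on $k[G]$. Then $U({\mathfrak g})_J$ is an AS regular noetherian domain
of global dimension $\dim{\mathfrak g}$. It is Auslander regular and
Cohen-Macaulay.
\end{corollary}

\begin{proof}
The Poincar\'e-Birkhoff-Witt filtration consists of finite-dimensional
$G$-submodules. So it is also a filtration of $U=U({\mathfrak g})_J$, and
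$\gr U=\Sym({\mathfrak g})_J$. By Lemma \ref{lem6.1} and Theorem
\ref{thm5.3}, $\gr U$ is a noetherian domain which is Auslander regular
and Cohen-Macaulay.

Hence $U$ is a noetherian domain and is Auslander regular, and
$j(M)=j(\gr M)$ for a good filtration on a finitely generated module $M$
\cite{Bj}. Since also $\GKdim M=\GKdim\gr M$, the algebra $U$ is
Cohen-Macaulay. A connected graded Auslander regular algebra satisfies
(AS2) \cite[Theorem 6.3]{Lev}. Its global dimension is then $j(k)$, which
equals $\GKdim U=\dim{\mathfrak g}$.
\end{proof}

The corollary applies, for example, to the two-generator enveloping
algebra of global dimension four that appears in \cite{LPWZ} as
$D(-2,1)$.

The arguments of Section \ref{sect5} use the Hecke symmetry only to
produce a good reduction over a finite field. This suggests the following
question, which we cannot answer.

\begin{question}
\label{que6.3}
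Let $A$ be an AS regular algebra over a finite field $F$, with Hilbert
series $(1-t)^{-d}$. Is there a graded embedding of $A$ in
$F[x_1,\dots,x_d]\otimes\bar B$, for some nonzero finite-dimensional
algebra $\bar B$, which makes the larger ring a free $A$-module?
\end{question}

\begin{thebibliography}{LPWZ}

\bibitem[ASc]{ASc}
M. Artin and W. Schelter, \emph{Graded algebras of global dimension $3$},
Adv. Math. \textbf{66} (1987), 171--216.

\bibitem[ATV1]{ATV1}
M. Artin, J. Tate, and M. Van den Bergh, \emph{Some algebras associated to
automorphisms of elliptic curves}, The Grothendieck Festschrift, Vol. I,
Birkh\"auser, Boston, 1990, 33--85.

\bibitem[ATV2]{ATV2}
\bysame, \emph{Modules over regular algebras of dimension $3$},
Invent. Math. \textbf{106} (1991), 335--388.

\bibitem[BEO]{BEO}
D. Benson, P. Etingof, and V. Ostrik, \emph{New incompressible symmetric
tensor categories in positive characteristic}, Duke Math. J. \textbf{172}
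(2023), 105--200.

\bibitem[Bj]{Bj}
J.-E. Bj\"ork, \emph{The Auslander condition on Noetherian rings},
Lecture Notes in Math. 1404, Springer, Berlin, 1989, 137--173.

\bibitem[Co]{Co}
K. Coulembier, \emph{Monoidal abelian envelopes}, Compos. Math.
\textbf{157} (2021), 1584--1609.

\bibitem[Da]{Da}
A.A. Davydov, \emph{Totally positive sequences and $R$-matrix quadratic
algebras}, J. Math. Sci. \textbf{100} (2000), 1871--1876.

\bibitem[DD]{DD}
R. Dipper and S. Donkin, \emph{Quantum $GL_n$}, Proc. London Math. Soc.
(3) \textbf{63} (1991), 165--211.

\bibitem[Do1]{Do1}
S. Donkin, \emph{Standard homological properties for quantum $GL_n$},
J. Algebra \textbf{181} (1996), 235--266.

\bibitem[Do2]{Do2}
\bysame, \emph{The $q$-Schur algebra}, London Math. Soc. Lecture Note
Ser. 253, Cambridge Univ. Press, 1998.

\bibitem[DPS]{DPS}
J. Du, B. Parshall, and L. Scott, \emph{Quantum Weyl reciprocity and
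tilting modules}, Comm. Math. Phys. \textbf{195} (1998), 321--352.

\bibitem[Ek]{Ek}
E.K. Ekstr\"om, \emph{The Auslander condition on graded and filtered
Noetherian rings}, Lecture Notes in Math. 1404, Springer, Berlin, 1989,
220--245.

\bibitem[EG]{EG}
P. Etingof and S. Gelaki, \emph{On cotriangular Hopf algebras},
Amer. J. Math. \textbf{123} (2001), 699--713.

\bibitem[GV]{GV}
T. Gateva-Ivanova and M. Van den Bergh, \emph{Semigroups of $I$-type},
J. Algebra \textbf{206} (1998), 97--112.

\bibitem[Ge]{Ge}
S. Gelaki, \emph{Twisting of affine algebraic groups, I},
Int. Math. Res. Not. (2015), no. 16, 7552--7574.

\bibitem[Gu]{Gu}
D.I. Gurevich, \emph{Algebraic aspects of the quantum Yang-Baxter
equation}, Leningrad Math. J. \textbf{2} (1991), 801--828.

\bibitem[Hai]{Hai}
Ph\`ung H\^o Hai, \emph{Poincar\'e series of quantum spaces associated to
Hecke operators}, Acta Math. Vietnam. \textbf{24} (1999), 235--246.

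\bibitem[Hap]{Hap}
D. Happel, \emph{Triangulated categories in the representation theory of
finite-dimensional algebras}, London Math. Soc. Lecture Note Ser. 119,
Cambridge Univ. Press, 1988.

\bibitem[H\"a]{Ha}
M. H\"arterich, \emph{Murphy bases of generalized Temperley-Lieb
algebras}, Arch. Math. \textbf{72} (1999), 337--345.

\bibitem[In]{In}
C. Ingalls, \emph{A classification of four-dimensional Koszul
Artin-Schelter regular algebras whose Nakayama automorphism has distinct
eigenvalues}, arXiv:2612.06596.

\bibitem[Ja]{Ja}
J.C. Jantzen, \emph{Representations of algebraic groups}, second edition,
Amer. Math. Soc., Providence, 2003.

\bibitem[Lev]{Lev}
T. Levasseur, \emph{Some properties of non-commutative regular graded
rings}, Glasgow Math. J. \textbf{34} (1992), 277--300.

\bibitem[LPWZ]{LPWZ}
D.-M. Lu, J.H. Palmieri, Q.-S. Wu, and J.J. Zhang, \emph{Regular algebras
of dimension 4 and their $A_\infty$-Ext-algebras}, Duke Math. J.
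\textbf{137} (2007), 537--584. Numbering follows arXiv:math/0411497.

\bibitem[Ri]{Ri}
C.M. Ringel, \emph{The category of modules with good filtrations over a
quasi-hereditary algebra has almost split sequences}, Math. Z.
\textbf{208} (1991), 209--223.

\bibitem[Ro]{Ro}
D. Rogalski, \emph{Artin-Schelter regular algebras}, arXiv:2307.03174.

\bibitem[Sch]{Sch}
P. Schauenburg, \emph{Hopf bi-Galois extensions}, Comm. Algebra
\textbf{24} (1996), 3797--3825.

\bibitem[Sk]{Sk}
S. Skryabin, \emph{On the graded algebras associated with Hecke
symmetries}, J. Noncommut. Geom. \textbf{14} (2020), 937--986.

\bibitem[StaZ]{StaZ}
J.T. Stafford and J.J. Zhang, \emph{Homological properties of (graded)
Noetherian PI rings}, J. Algebra \textbf{168} (1994), 988--1026.

\bibitem[SteZ]{SteZ}
D.R. Stephenson and J.J. Zhang, \emph{Growth of graded Noetherian rings},
Proc. Amer. Math. Soc. \textbf{125} (1997), 1593--1605.

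\bibitem[TV]{TV}
J. Tate and M. Van den Bergh, \emph{Homological properties of Sklyanin
algebras}, Invent. Math. \textbf{124} (1996), 619--647.

\bibitem[Ul]{Ul}
K.-H. Ulbrich, \emph{Fibre functors of finite dimensional comodules},
Manuscripta Math. \textbf{65} (1989), 39--46.

\bibitem[Wa]{Wa}
M. Wambst, \emph{Complexes de Koszul quantiques}, Ann. Inst. Fourier
\textbf{43} (1993), 1089--1156.

\end{thebibliography}
\end{document}
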